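\documentclass[oneside]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\def\Tr{\operatorname{Tr}}
\def\Sp{\operatorname{sp}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\esp{\mathbb E}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\def\lmax{\lambda_{\max}}
\def\bA{\mathbf A}
\def\ba{\mathbf a}
\def\la{\langle}
\def\ra{\rangle}
\title{Strong freeness over the diagonal\\ for permutation invariant random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We locate the spectrum of a self-adjoint polynomial in independent permutation invariant random matrices, assuming only a bound on their operator norms. Apart from a bounded number of outliers, the eigenvalues are close to the spectrum of the same polynomial in copies of the matrices that are free over the diagonal. The eigenvectors of the outliers are close to the span of finitely many graph monomials applied to the constant vector. Under invariance by signed permutations there are no outliers, and the two spectra are close in Hausdorff distance. The matrices need not be sparse, delocalized or convergent, and their diagonals are arbitrary.
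\end{abstract}

\section{Introduction}

Free probability makes two predictions about a self-adjoint polynomial in large independent random matrices.
\begin{enumerate}
\item The bulk of the eigenvalues follows the distribution of the same polynomial in free variables \cite{Voi}.
\item Every eigenvalue is close to the spectrum of this free model. This is \emph{strong} asymptotic freeness, proved for GUE matrices in \cite{HT} and for strongly convergent unitarily invariant families in \cite{CM}.
\end{enumerate}
Matrices that are only invariant under permutations belong to traffic probability \cite{Male}. For them the two predictions have had a different status.
\begin{enumerate}
\item The first holds in general, provided that freeness is taken with amalgamation over the diagonal. This is the theorem of Au, C\'ebron, Dahlqvist, Gabriel and Male \cite{ACDGM}. It gives no information on a set of $o(N)$ eigenvalues.
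\item The second is known for particular models, such as uniform permutation matrices \cite{BC}. It cannot hold without exceptions, as the top eigenvalue of a random regular graph shows.
\end{enumerate}
We prove the second prediction for all bounded permutation invariant matrices, and show that the constant vector is the only source of exceptions.

\subsection{Background}

We write $[N]=\{1,\dots,N\}$, $\Delta M$ for the diagonal part of a matrix $M$, and $M^\circ=M-\Delta M$. A family of random matrices is \emph{permutation invariant} if its law is unchanged when all its members are conjugated by a given permutation matrix. Throughout, we make the following assumption.
\begin{itemize}
\item[(H)] $\bA_{N,1},\dots,\bA_{N,L}$, $L\geq2$, are independent finite families of random $N\times N$ matrices of operator norm at most $1$. All of them, with at most one exception, are permutation invariant.
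\end{itemize}

\begin{Def}\label{def:free}
Let $\mathbb F$ be the free group with generators $u_{\ell,i}$, $\ell\in[L]$, $i\in[N]$, acting on $\ell^2(\mathbb F)$ by left translation. Set $U_\ell=\operatorname{diag}(u_{\ell,1},\dots,u_{\ell,N})$. The \emph{free copies} of the families are the operators $\ba_{N,\ell}=U_\ell\bA_{N,\ell}U_\ell^*$ on $\C^N\otimes\ell^2(\mathbb F)$.
\end{Def}

Take as conditional expectation $\Delta$ tensored with the canonical trace of $\mathbb F$. Then $\ba_{N,\ell}$ has the same diagonal-valued distribution as $\bA_{N,\ell}$. The copies are free over the diagonal, because an alternating product of copies of matrices with zero diagonal involves only nontrivial reduced words. So Definition \ref{def:free} realizes the reduced amalgamated free product of the actual sample. We write $\bA_N$ and $\ba_N$ for the unions of the families.

Strong convergence in permutation models goes back to Friedman's theorem \cite{Fri}. Bordenave and Collins \cite{BC} proved it for uniform permutations and matchings, and Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} gave a quantitative proof. It has been extended to free products of finite groups \cite{BJ} and applied to zig-zag products \cite{DM}. In these works the limit is the regular representation of a fixed group.

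Two papers compare permutation invariant matrices directly with their amalgamated free product. Timhadjelt \cite{Tim} bounds the second eigenvalue of the sum of a uniform permutation and a sparse bistochastic matrix. The bound is the maximum of an approximate spectral radius of the free sum and of further parameters of the matrix. Imbert \cite{Imb} describes the free sum as an operator on a tree-like graph, and proves rates of convergence for the diagonal of the resolvent at large spectral parameter. The use of a free model that depends on $N$ to locate all the eigenvalues is in the spirit of \cite{BBvH}, which treats Gaussian matrices.

\subsection{Strong asymptotic freeness over the diagonal}

Let $\mathcal F_k$ be the set of monomials built from the identity and at most $k$ letters (the matrices and their adjoints) by taking products and applying $\Delta$. These are the graph monomials of \cite[Section 4.1]{ACDGM} that consist of a path with oriented cacti attached and have at most $k$ edges. The set $\mathcal F_k$ is finite and independent of $N$.

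A \emph{polynomial} is a non-commutative $*$-polynomial with coefficients in $\mathcal M_d(\C)$, where $d$ is fixed. With $\one=(1,\dots,1)$, we set
\[
\mathcal V_k=\C^d\otimes\operatorname{span}\{g(\bA_N)\one:\ g\in\mathcal F_k\}.
\]

\begin{Th}\label{th:outliers}
Assume (H). Let $P$ be a self-adjoint polynomial and $0<\eps<1$. There is an integer $k$, depending only on $P$ and $\eps$, such that for $N$ large the following holds with probability at least $1-\eps$. Let $\mathcal O$ be the span of the eigenvectors of $P(\bA_N)$ whose eigenvalues are at distance more than $\eps$ from $\Sp P(\ba_N)$. Then every unit vector of $\mathcal O$ is within distance $\eps$ of $\mathcal V_k$. In particular $\dim\mathcal O\leq d\,|\mathcal F_k|$.
\end{Th}

Signed permutations do not single out the constant vector, and for them the comparison is complete.

\begin{Th}\label{th:signed}
Assume (H), with invariance under signed permutation matrices in place of permutation matrices. Then for every self-adjoint polynomial $P$, the Hausdorff distance between $\Sp P(\bA_N)$ and $\Sp P(\ba_N)$ tends to zero in probability. Consequently $\|P(\bA_N)\|-\|P(\ba_N)\|\to0$ in probability for every polynomial $P$.
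\end{Th}

\subsection{Method}

After linearization, we have to bound the top eigenvalue of a sum. There are three steps.

First, we reveal finitely many rounded iterations of the subordination equations. Given this information, the permutations are uniform within boundedly many classes, on which the subordination functions are almost constant. Conditioning of this kind is used for sparse random graphs in \cite{BCO,CLR}. Classes of size $o(N)$ cannot be avoided, and we show by an entropy argument that they carry no cycle.

Second, we turn outliers into real zeros of a non-backtracking determinant, by a weighted Ihara--Bass formula as in \cite{BC}. An interpolation with switchings bounds the expected logarithm of this determinant off the real axis, uniformly in $N$.

Third, traces of fixed powers show that this expectation has an analytic limit, which excludes the zeros. The scheme of controlling a determinant and then computing traces comes from \cite{BCG}; see also \cite{MR}. Identifying outliers through a correction of order one is also the principle of \cite{CGTV}.

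Section \ref{sec:results} states the operator inequality behind Theorems \ref{th:outliers} and \ref{th:signed}, Section \ref{sec:examples} gives examples, and Section \ref{sec:proofs} contains the proofs.

\section{Statements of results}\label{sec:results}

\subsection{An operator inequality}

We write $\lmax$ for the top of the spectrum of a self-adjoint operator, and
\[
\Pi_k=I_d\otimes\frac1N\sum_{g\in\mathcal F_k}g(\bA_N)\one\one^*g(\bA_N)^*.
\]
This is a positive matrix with range $\mathcal V_k$.

\begin{Th}\label{th:main}
Assume (H). For every self-adjoint polynomial $P$ and every $\eps>0$ there are integers $k$ and $N_0$, depending only on $P$ and $\eps$, such that for $N\geq N_0$, with probability at least $1-\eps$,
\begin{equation}\label{eq:main}
P(\bA_N)\ \leq\ \lmax\big(P(\ba_N)\big)+\eps+k\,\Pi_k.
\end{equation}
\end{Th}

The exceptional family in (H) may be deterministic. In particular, polynomials in invariant families may have bounded deterministic diagonal coefficients, as in \cite[Theorem 1.2]{ACDGM}.

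\subsection{The case of sums}

For sums, the exceptional directions are indicators of large sets. On $\mathcal M_d\otimes\mathcal M_N$, permutations, $\Delta$ and $U_\ell$ act on the second factor. Thus the entries of such a matrix, diagonal ones included, are $d\times d$ blocks.

\begin{Prop}\label{prop:sum}
Let $Y_1,\dots,Y_L$ be independent, permutation invariant, self-adjoint contractions in $\mathcal M_d\otimes\mathcal M_N$. Set
\[
H=\sum_\ell Y_\ell,\qquad h=\sum_\ell U_\ell Y_\ell U_\ell^*.
\]
For every $\eps>0$ there is $k_0=k_0(\eps,L,d)$ with the following property. Let $\alpha_N\to0$ with $\alpha_NN\to\infty$. With probability tending to one, there are at most $k_0$ disjoint subsets of $[N]$, each of size at least $\alpha_NN$, such that
\[
\la v,Hv\ra\leq(\lmax(h)+\eps)\|v\|^2
\]
for every $v\in(\C^d)^N$ whose sum over each of these sets vanishes.
\end{Prop}

Our proofs give no rate of convergence. They use the bound on operator norms in an essential way, so they do not cover the unbounded models of \cite[Section 2.2]{ACDGM}.

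\section{Examples}\label{sec:examples}

\begin{enumerate}
\item \emph{Mixed models.} Theorem \ref{th:outliers} applies to polynomials in an arbitrary bounded deterministic matrix, a randomly relabeled graph of bounded degree, and a randomly relabeled matrix that is diagonal in the Fourier basis. It also covers the percolated cycles and the conjugates by unitary Brownian motion simulated in \cite[Section 3]{ACDGM}.

\item \emph{Outliers occur.} Let the $Y_\ell$ be $L\geq3$ uniform perfect matchings. Then $h$ is a direct sum of adjacency operators of the $L$-regular tree, and $L$ is an outlier of $H$. The proof of Proposition \ref{prop:sum} produces the single set $[N]$, so we recover Friedman's theorem for this model.

\item \emph{Without signs only one inclusion holds.} Take $Y_1=-Y_2=\one\one^*/N$. Then $H=0$, whereas $h$ is a difference of two almost orthogonal projections and $\|h\|\to1$.

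\item \emph{The free model has to be random.} Let $Y_1,Y_2$ be independent uniform diagonal projections of rank $\lfloor\sqrt N\rfloor$. The common spectrum of $H$ and $h$ contains $2$ with probability tending to $1-e^{-1}$. So no deterministic set can replace $\Sp P(\ba_N)$ in Theorem \ref{th:signed}.
\end{enumerate}

\section{Proof of the theorems}\label{sec:proofs}

Conjugating all the families by one independent uniform permutation matrix does not affect our statements. We may therefore assume that every family is invariant. By conditioning, we may then assume that the $\ell$-th family is a deterministic one with indices permuted by $\sigma_\ell$, where $\sigma=(\sigma_1,\dots,\sigma_L)$ is uniform. Our estimates hold along arbitrary sequences of deterministic families, hence uniformly in them.

Until Section \ref{sec:proofmain} we consider sums, with
\[
Y_\ell(i,j)=A_\ell(\sigma_\ell(i),\sigma_\ell(j))
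\]
for deterministic self-adjoint contractions $A_\ell\in\mathcal M_d\otimes\mathcal M_N$. We call $i\in[N]$ a \emph{vertex}, and a pair $(\ell,a)\in[L]\times[N]$ a \emph{port} of \emph{color} $\ell$. The vertex $i$ consists of the $L$ ports $(\ell,\sigma_\ell(i))$. A matrix or vector of color $\ell$ can be read on ports or, through $\sigma_\ell$, on vertices, and we use one symbol for both. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm, $\one_C$ for the indicator vector of a set $C$, and $\xi_C=\one_C/\sqrt{|C|}$.

\subsection{The free sum}

The operator $h$ acts on square summable $\C^d$-valued functions on $[N]\times\mathbb F$. The \emph{cells} of color $\ell$ are the sets $\{(i,u_{\ell,i}w):i\in[N]\}$, $w\in\mathbb F$. They partition $[N]\times\mathbb F$, and $U_\ell Y_\ell U_\ell^*$ acts as $Y_\ell$ on each of them. Since the generators are free, the incidence graph of points and cells is a forest. Right translations commute with $h$ and permute the cells of each color transitively.

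\begin{Lem}\label{lem:subord}
On the half-plane $\Re\lambda>\lmax(h)$ there are analytic functions $\Theta_\ell(\lambda)$, with diagonal values, such that
\begin{gather*}
\Theta_\ell(\bar\lambda)=\Theta_\ell(\lambda)^*,\qquad \Im\Theta_\ell\leq0\ \text{ if }\Im\lambda\geq0,\\
\|\Theta_\ell\|\leq1+(\Re\lambda-\lmax(h))^{-1},
\end{gather*}
and such that the following holds with $\Omega_\ell=\lambda-\sum_{\ell'\neq\ell}\Theta_{\ell'}$. The compression of $(\lambda-h)^{-1}$ to a cell of color $\ell$ is $(\Omega_\ell-Y_\ell)^{-1}$, and
\begin{equation}\label{eq:subord}
\Delta(\Omega_\ell-Y_\ell)^{-1}=\Big(\lambda-\sum_{\ell'}\Theta_{\ell'}\Big)^{-1}.
\end{equation}
Both $\Omega_\ell-Y_\ell$ and $\lambda-\sum_{\ell'}\Theta_{\ell'}$ have real part at least $\Re\lambda-\lmax(h)$.
\end{Lem}

\begin{proof}
For a point $x=(i,w)$, let $B$ be the set of the other points that are connected to $x$ through its cell of color $\ell$. Set
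\[
\Theta_\ell(i,i)=Y_\ell(i,i)+h_{xB}(\lambda-h_{BB})^{-1}h_{Bx}.
\]
This does not depend on $w$. It has the first three properties because $h_{BB}\leq\lmax(h)$ and $\|h_{Bx}\|\leq1$. By the forest structure, the Schur complement of $\lambda-h$ onto a cell of color $\ell$ is $\Omega_\ell-Y_\ell$, and the one onto $x$ is $\lambda-\sum_{\ell'}\Theta_{\ell'}(i,i)$. This proves \eqref{eq:subord}. Schur complements inherit positive lower bounds on the real part.
\end{proof}

For diagonal $\Omega$ set $\Phi_\ell(\Omega)=\Omega-(\Delta(\Omega-Y_\ell)^{-1})^{-1}$, so that \eqref{eq:subord} reads $\Theta_\ell=\Phi_\ell(\Omega_\ell)$. By Schur's formula, on the set $\{\Omega\geq1+\kappa\}$ the map $\Phi_\ell$ is bounded by $1+\kappa^{-1}$ and is $\kappa^{-2}$-Lipschitz.

\subsection{Exploration of the permutations}\label{sec:explore}

We fix a large constant $b$, depending only on $L$. An \emph{exploration} is specified by points $\lambda_1,\dots,\lambda_p\in[b-1,b]$ and an accuracy $\gamma>0$. It maintains diagonal self-adjoint \emph{messages} $m_\ell(\lambda_q)$, initially zero. At step $t=1,\dots,t_*$, the color $s(t)\equiv t \pmod L$ replaces its messages by roundings of
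\[
\Phi_{s(t)}\Big(\lambda_q-\sum_{\ell\neq s(t)}m_\ell(\lambda_q)\Big),\qquad q\in[p].
\]
To round, we replace each of the $d^2$ real coordinates $x$ of each block by $\gamma'\lfloor x/\gamma'+\zeta_t\rfloor$. Here the \emph{shifts} $\zeta_t$ are uniform on $[0,1]$, independent of each other and of $\sigma$.

For $b$ large and $\gamma'$ small, the messages have norm at most $3$, and before rounding each update is $\frac12$-Lipschitz. We can thus choose $\gamma'$ and $t_*$, depending only on $\gamma,L,d$, so that for every $\sigma$ the final messages satisfy
\begin{equation}\label{eq:accuracy}
\|m_\ell(\lambda_q)-\Theta_\ell(\lambda_q)\|\leq\gamma.
\end{equation}

The \emph{history} of a vertex is the list of the rounded blocks computed at that vertex so far. The number of possible histories is bounded independently of $N$. The \emph{classes} after step $t$ are the sets of vertices with a common history. For such a class $C$, we denote by $C^-$ the class after step $t-1$ that contains it.

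Let $\mathcal G_t$ be generated by $\zeta_1,\dots,\zeta_t$, the classes after step $t$ with their histories, and their images $\sigma_\ell(C)$. \emph{Given $\mathcal G_t$, the bijections $\sigma_\ell:C\to\sigma_\ell(C)$ are independent and uniform.} This follows by induction. Read on the ports of color $s(t)$, the new messages are determined by $\mathcal G_{t-1}$ and $\zeta_t$. So the new information only says that each $\sigma_\ell$ maps certain sets onto certain sets. An \emph{outcome} is a value of the data generating $\mathcal G_{t_*}$, and $\sigma$ is \emph{admissible} if it is compatible with the outcome.

A \emph{word} of color $\ell$ and length $j$ is an $N\times N$ matrix $D_0B_1D_1\cdots B_jD_j$ on the ports of color $\ell$. Each $B_i$ is the identity or one of the $d^2$ scalar components of $A_\ell$. Each $D_i$ is the identity, the projection on a final class, or the projection on a single port. Words are contractions and are stable under adjoints.

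The next lemma says that a class made rare by one color is isolated in all the other colors.

\begin{Lem}\label{lem:reloc}
Fix an exploration, $j\geq1$ and $\delta>0$. There is $\beta>0$, independent of $N$ and of the $A_\ell$, such that with probability at least $1-\delta$,
\[
|\la\xi_C,W^\circ\xi_{C'}\ra|\leq\delta
\]
for every step $t$, all classes $C,C'$ after step $t$ with $|C|\leq\beta|C^-|$, and every word $W$ of length $j$ and color $\ell\neq s(t)$.
\end{Lem}

\begin{proof}
By a union bound we may fix $t$, $\ell$, the histories of $C$ and $C'$, and the pattern of $W$, leaving only the single ports free. We condition on $\mathcal G_{t-1}$ and $\zeta_t$. This determines $r=|C|$, $r'=|C'|$ and $n=|C^-|$, and we assume $r,r'\geq1$ and $r\leq\beta n$.

Let $I$ contain each vertex of $C$ independently with probability $\frac12$. Then $\la\one_C,W^\circ\one_{C'}\ra$ is the average over $I$ of $\la\one_I,W\one_{C'\setminus I}\ra$, multiplied by $4$ if $C'=C$ and by $2$ otherwise. So it suffices to show that the bounded random variable
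\begin{equation}\label{eq:reloc}
(rr')^{-1/2}\sup_W|\la\one_I,W\one_{C'\setminus I}\ra|
\end{equation}
tends to zero in probability as $\beta\to0$, uniformly in all the data.

\emph{A coupling.} Sample $\sigma^0$ from the conditional law. The sets $C,C'$ are determined by $\sigma^0_{s(t)}$. Sample $I$, and then a uniform subset $I'$ of $C^-$ with $|I'|=|I|$. By a fixed rule, choose a permutation $\pi$ that maps $I$ onto $I'$ and fixes every point outside $I\cup I'$. Put $\sigma_\ell=\sigma_\ell^0\circ\pi$ and leave the other colors unchanged.

Since $\sigma^0_\ell|_{C^-}$ is uniform and independent of $(\sigma^0_{s(t)},I,\pi)$, the pair $(\sigma,I)$ has the right law. We explore $\sigma$ and $\sigma^0$ with the same shifts. Let $\mathcal H$ be generated by $\sigma^0$, $I$ and all the shifts. Given $\mathcal H$, the set of ports $\hat I=\sigma_\ell(I)$ is a uniform subset of size $|I|$ of a set of size $n$.

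The sets $\sigma_\ell(C'\setminus I)$ and $\sigma_\ell^0(C'\setminus I)$ differ by at most $2|C'\cap I'|$ ports, hence by at most $2\beta r'$ on average. In \eqref{eq:reloc} we may therefore replace $\one_{C'\setminus I}/\sqrt{r'}$ by an $\mathcal H$-measurable vector $x$ on ports, with $\|x\|\leq1$.

\emph{Few histories change.} The two explorations give the same histories up to step $t$. Suppose that after some step $t'\geq t$ they differ at $n'$ vertices. At the next step, the matrices $\Omega-Y_{s(t'+1)}$ to be inverted differ by rank $O(n'+r)$. Their inverses then differ by $O(n'+r)$ in trace norm. So the differences between the blocks to be rounded have norms summing to $O(n'+r)$.

A fresh shift rounds two numbers $y,y'$ differently with probability at most $|y-y'|/\gamma'$. By induction, the final histories differ at $O(r)$ vertices on average. Hence, with probability $1-O(1/M)$, each $D_i$ differs on at most $Mr$ ports from an $\mathcal H$-measurable diagonal projection $D_i^0$. For a single port we take $D^0_i=0$.

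\emph{Entropy.} Let $\tau>0$ and $\|y\|\leq1$. The set $S=\{a:|y_a|^2>\tau^2/(Mr)\}$ has at most $Mr/\tau^2$ elements. Up to an error $\tau$, we may replace $D_iy$ by the vector that equals $D_iy$ on $S$ and $D_i^0y$ elsewhere. There are at most $2^{|S|}$ such vectors. By iteration, every possible $Wx$ is within $(j+1)\tau$ of an $\mathcal H$-measurable set of at most $2^{(j+1)Mr/\tau^2}$ vectors of the unit ball.

For $y$ in this set, let $S'=\{a:|y_a|^2>\tau^2/r\}$, so that $|S'|\leq r/\tau^2$. We have
\[
r^{-1/2}|\la\one_{\hat I},y\ra|\leq\tau+\big(|\hat I\cap S'|/r\big)^{1/2},
\]
and, for $\beta<\tau^2$,
\[
\mathbb P\big(|\hat I\cap S'|\geq\tau^2r\mid\mathcal H\big)\leq2^r(\beta/\tau^2)^{\tau^2r}.
\]
For fixed $M$ and $\tau$, the union bound over $y$ tends to zero as $\beta\to0$, uniformly in $r\geq1$. We conclude by letting $M\to\infty$ and $\tau\to0$.
\end{proof}

Fix $\delta_0>0$. Call an outcome \emph{regular} if the conclusion of Lemma \ref{lem:reloc} holds with $\delta=2^{-j}\delta_0$ for every $j$. This has probability at least $1-\delta_0$, and $\delta_0$ is arbitrary. Hence, to show that an event has probability tending to zero, it suffices to show that its conditional probability does so along every sequence of regular outcomes with $N\to\infty$.

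Given such a sequence, we may pass to subsequences. We assume that the set of histories that occur is constant, that all ratios $|C|/|C^-|$ converge, and that each final class has a size that is constant or tends to infinity. We also fix one of the finitely many values of $\sigma$ on the bounded classes, and split these classes into singletons. We call the singletons and the unbounded classes \emph{parts}, and the whole sequence a \emph{regular sequence}.

Let $\mathfrak A_\ell$ be the $C^*$-algebra of bounded sequences of matrices generated by bounded sequences in $\mathcal M_d$ and by sequences of words of color $\ell$ and fixed length.

\begin{Lem}\label{lem:acyclic}
Along a regular sequence, let $C_1,\dots,C_k,C_{k+1}=C_1$ be parts of size $o(N)$, and let $\ell_1\neq\ell_2\neq\dots\neq\ell_k\neq\ell_1$. If $W_i$ is a scalar component of an element of $\mathfrak A_{\ell_i}$ for each $i$, then
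\[
\prod_{i=1}^k\la\xi_{C_i},W_i^\circ\xi_{C_{i+1}}\ra\longrightarrow0.
\]
\end{Lem}

\begin{proof}
By linearity and density we may assume that the $W_i$ are words. Each $C_i$ is contained, at some step, in a class $C$ with $|C|/|C^-|\to0$. Let $t$ be the last step at which this happens for some index, and let $i$ be such an index. Then every part of the cycle has size comparable to that of the class containing it after step $t$.

One of the colors $\ell_{i-1},\ell_i$ differs from $s(t)$. Taking adjoints if necessary, suppose it is $\ell_i$. Multiply $W_i$ on the left and on the right by the projections on $C_i$ and $C_{i+1}$. Regularity, applied to this word and to the classes after step $t$ that contain $C_i$ and $C_{i+1}$, shows that the $i$-th factor tends to zero.
\end{proof}

\subsection{Non-backtracking determinants}

In this section $[N]$ is divided into a bounded number of parts. The restrictions of the $\sigma_\ell$ to the parts are independent uniform bijections onto given sets.

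Let $T=\bigoplus_\ell T_\ell$ be a deterministic matrix on the $LN$ ports, with $d\times d$ entries and $\Delta T=0$. For $I\subset[N]$, let $J_{\sigma,I}$ have entry $I_d$ between any two distinct ports of a same vertex $i\in I$, and zero entries elsewhere. We put $J=J_{\sigma,[N]}$.

\begin{Lem}\label{lem:logdet}
Let $\kappa\geq2$. Assume that $\|T\|\leq\kappa$ and $\|(1-TJ_{\sigma,I})^{-1}\|\leq\kappa$ for all admissible $\sigma$ and all $I$. Then
\[
\big|\esp\log|\det(1-TJ)|\big|\leq\exp(\kappa^{c_0}),
\]
where $c_0$ depends only on $d$, $L$ and the number of parts.
\end{Lem}

\begin{proof}
In this proof, $\lesssim$ and $O(\cdot)$ hide fixed powers of $\kappa$. Let $R=(1-TJ_{\sigma,I})^{-1}T$. A vertex used as a subscript of $R$ stands for the set of its ports. Consider
\[
f(\sigma,I)=\log|\det(1-TJ_{\sigma,I})|,\qquad z(\sigma,I)=\sum_i\|R_{ii}\|_2^2.
\]
Both vanish for $I=\emptyset$. Let $I$ contain each vertex independently with probability $t$. For $F\in\{f,z\}$,
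\begin{equation}\label{eq:russo}
\frac{d}{dt}\esp F=\sum_C|C|\ \esp\big[F(\sigma,I\cup\{j_1\})-F(\sigma,I\setminus\{j_1\})\big],
\end{equation}
where $C$ runs over the parts and $j_1$ is uniform in $C$. We show that each term is $O(1+\esp z)$. Gronwall's lemma then bounds $\esp z$, and an integration bounds $\esp f$.

Fix $C$ and put $n=|C|$. Let $j_1,\dots,j_L$ be independent and uniform in $C$, and let $S$ be the set of their ports. A \emph{modification} is an admissible pair $(\sigma',I')$ that agrees with $(\sigma,I)$ outside these vertices. Let $R'$ be the corresponding matrix. The difference $V=J_{\sigma',I'}-J_{\sigma,I}$ is supported on pairs of ports of $S$ with different colors, and
\begin{equation}\label{eq:resolvent}
R'-R=RVR'=RVR+RVR'VR,\qquad(1-RV)^{-1}=1+R'V.
\end{equation}
In particular $\|R'_{SS}\|\lesssim\|R_{SS}\|$. Define $\Xi_f=-R$ and $\Xi_z=2R(\bigoplus_iR_{ii})^*R$, which have norm $O(1)$. For ports $a,a'$ set
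\[
w(a,a')=\sum_i\|R_{ia}\|^2\|R_{a'i}\|^2,
\]
and let
\[
e=\|R_{SS}\|^2+\|(\Xi_z)_{SS}\|^2+\sum w(a,a'),
\]
the last sum being over the pairs of ports of $S$ with different colors.

\emph{Expansion.} Every modification satisfies
\begin{equation}\label{eq:taylor}
F(\sigma',I')-F(\sigma,I)=\Re\Tr(\Xi_FV)+O(e).
\end{equation}
For $f$, the left side is $\log|\det(1-R_{SS}V)|$. The matrix in this determinant has bounded size, and it and its inverse are $O(1)$. So \eqref{eq:taylor} is Taylor's formula.

For $z$, we may compute $z(\sigma',I')$ with the vertices of $\sigma$ instead of those of $\sigma'$, at a cost $O(\|R'_{SS}\|^2)$. The difference becomes
\[
2\Re\sum_i\Tr\big(R_{ii}^*(R'-R)_{ii}\big)+\sum_i\|(R'-R)_{ii}\|_2^2.
\]
By \eqref{eq:resolvent}, the first term is $\Re\Tr(\Xi_zV)+O(\|(\Xi_z)_{SS}\|\,\|R_{SS}\|)$. The second is $O(\sum w(a,a')+\|R_{SS}\|^2)$. This proves \eqref{eq:taylor}.

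\emph{The error.} We claim that
\begin{equation}\label{eq:error}
\esp e\lesssim(1+\esp z)/n.
\end{equation}
If a matrix $X$ does not depend on $j_1,\dots,j_L$, the average of $\|X_{SS}\|^2$ over these vertices is $O\big((\sum_i\|X_{ii}\|_2^2+\|X\|^2)/n\big)$. Since $\|\Xi_z\|_2^2\lesssim z$, this handles the first two terms of $e$.

Suppose that $a$ belongs to $j_q$ and $a'$ to $j_{q'}$, with $q\neq q'$. Summing over the ports of $C$, we get
\[
\esp w(a,a')\lesssim n^{-2}\,\esp\sum_i\Big(\sum_a\|R_{ia}\|^2\Big)\sum_{a'}\|R_{a'i}\|^2\lesssim n^{-1}.
\]
It remains to treat two ports of one vertex, say $j_1$. Define $\sigma^\times$ by composing each $\sigma_\ell$ with the transposition of $j_1$ and $j_\ell$. The tuples $(\sigma^\times,I,j_1,\dots,j_L)$ and $(\sigma,I,j_1,\dots,j_L)$ have the same law. For $\sigma^\times$, the ports of $j_1$ are $a_\ell=(\ell,\sigma_\ell(j_\ell))$.

The pair $(\sigma^\times,I)$ is a modification. For $a,a'\in S$ and $i\notin\{j_1,\dots,j_L\}$, \eqref{eq:resolvent} gives $\|R^\times_{ia}\|\lesssim\|R_{ia}\|+\|R_{iS}\|\,\|R_{SS}\|$, and similarly for $R^\times_{a'i}$. For the other $i$, these blocks lie in $R^\times_{SS}$. Hence
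\[
w^\times(a_\ell,a_{\ell'})\lesssim w(a_\ell,a_{\ell'})+\|R_{SS}\|^2.
\]
For $\ell\neq\ell'$ the right side has already been estimated. This proves \eqref{eq:error}.

\emph{Conclusion.} In \eqref{eq:russo} we may replace $\sigma$ by $\sigma^\times$. Both $(\sigma^\times,I\cup\{j_1\})$ and $(\sigma^\times,I\setminus\{j_1\})$ are modifications. The difference of their matrices $V$ is the matrix $J_*$ that joins the ports $a_1,\dots,a_L$. By \eqref{eq:taylor}, the expectation in \eqref{eq:russo} equals $\esp\Re\Tr(\Xi_FJ_*)+O(\esp e)$.

Averaged over $j_1,\dots,j_L$, the matrix $J_*$ becomes
\[
n^{-2}\sum_{\ell\neq\ell'}I_d\otimes\one_{\sigma_\ell(C)}\one_{\sigma_{\ell'}(C)}^*,
\]
which has trace norm $O(1/n)$. Together with \eqref{eq:error}, this gives the required bound.
\end{proof}

We now let $N\to\infty$. We assume that $\|T\|$ stays bounded, and that each part is a singleton or has size tending to infinity. Let $E$ be the orthogonal projection on the vectors that are constant on each part.

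\begin{Lem}\label{lem:traces}
\begin{enumerate}
\item Let $\ell_0\neq\ell_1\neq\dots\neq\ell_{k+1}$, and let $x,x'$ be deterministic unit vectors on the ports of colors $\ell_0$ and $\ell_{k+1}$. Then, reading all factors on vertices,
\[
\la x,T_{\ell_1}\cdots T_{\ell_k}x'\ra-\la x,ET_{\ell_1}E\cdots ET_{\ell_k}Ex'\ra\longrightarrow0
\]
in $L^2$, uniformly in $x,x'$ and in bounded $T$.
\item Let $\Lambda_\ell$ be positive diagonal matrices, constant on parts, and uniformly bounded together with their inverses. Assume that for some $\rho>0$ and all $\ell$,
\begin{equation}\label{eq:lyap}
\Delta\Big(T_\ell\Big(\sum_{\ell'\neq\ell}\Lambda_{\ell'}\Big)T_\ell^*\Big)\leq\rho^2\Lambda_\ell.
\end{equation}
Then there is $c$, independent of $k$, such that
\[
\limsup_N\big|\esp\Tr(TJ)^k-\Tr(ETEJ)^k\big|\leq ck\rho^k.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Note that $\Tr(TJ)^k$ is the sum of $\Tr(T_{\ell_1}\cdots T_{\ell_k})$ over $\ell_1\neq\dots\neq\ell_k\neq\ell_1$. In every product we expand in scalar components and insert the projections on the parts. A singleton cuts the product and turns the adjacent matrices into vectors.

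In this way, the trace and the first two moments in (1) reduce to expected sums attached to a graph $\Gamma$, which is a single cycle or a disjoint union of paths. Each edge has a color and a bounded deterministic matrix. Each inner vertex $v$ ranges over an unbounded part, of size $n_v$, and its two edges have different colors. An endpoint of a path takes a single value, and we set $n_v=1$ for it. Edges between inner vertices carry matrices with zero diagonal.

We group the terms according to the partition $\pi$ that records which inner vertices take equal values. The contribution of $\pi$ is
\begin{equation}\label{eq:pi}
(1+o(1))\prod_vn_v^{1-c_v/2}\prod_\ell\tau_\ell^0.
\end{equation}
Here $v$ runs over the inner vertices of the quotient $\Gamma^\pi$, and $c_v\geq2$ is the number of colors at $v$. The factor $\tau^0_\ell$ is the sum attached to the subgraph of color $\ell$ of $\Gamma^\pi$, taken over injective assignments of ports and divided by the product of $n_v^{1/2}$ over the vertices of that subgraph. Let $\tau_\ell$ be the same quantity without injectivity. Quotients with a loop contribute zero.

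We bound these sums as Mingo and Speicher do \cite{MS}. Order the vertices of a loopless graph without isolated vertices, and orient the edges accordingly. The sum is then a composition of the edge matrices, or their transposes, with the maps
\[
\sum_ae_a^{\otimes\mathrm{out}(v)}(e_a^*)^{\otimes\mathrm{in}(v)}.
\]
Such a map has norm $n_v^{1/2}$ if $v$ is a source or a sink, and norm $1$ otherwise. Hence $\tau_\ell=O(1)$. If an inner vertex $v$ has two distinct neighbors in color $\ell$, we can place it between them in the order, and so $\tau_\ell=O(n_v^{-1/2})$. Merging two inner vertices also gains a factor $n_v^{-1/2}$ from the normalization. Thus $\tau_\ell^0=\tau_\ell+o(1)$ by M\"obius inversion.

Consequently \eqref{eq:pi} tends to zero unless each inner vertex of $\Gamma^\pi$ has exactly two colors, and one neighbor in each. In that case, once parallel edges of equal color are merged, $\Gamma\to\Gamma^\pi$ is a covering map. For a union of paths this forces $\pi$ to be trivial, because endpoints are never identified. Up to $o(1)$, the trivial partition contributes the expression in which $E$ is inserted everywhere. This proves (1).

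For a cycle of length $k$, there remain the partitions into residues modulo a proper divisor $r$ of $k$. Up to $o(1)$, such a partition contributes
\[
\sum_{\ell_1\neq\dots\neq\ell_r\neq\ell_1}\ \sum_{C_1,\dots,C_r}\ \frac1{|C_1|\cdots|C_r|}\sum_{(a_i,a_i')}\Tr\big(w^{k/r}\big),
\]
where $w=T_{\ell_1}(a_1,a_1')\cdots T_{\ell_r}(a_r,a_r')$. The $C_i$ are unbounded parts, $C_{r+1}=C_1$, $a_i\in\sigma_{\ell_i}(C_i)$ and $a_i'\in\sigma_{\ell_i}(C_{i+1})$.

Fix $\ell_1$ and $C_1$, and let $\Lambda$ be the value of $\Lambda_{\ell_1}$ on $C_1$. Apply \eqref{eq:lyap} $r$ times, starting from the last factor of $w$. This bounds by $\rho^{2r}\Lambda$ both each matrix $w\Lambda w^*$ and the weighted sum of these matrices over all the other indices. By the first bound, $w$ has spectral radius at most $\rho^r$, so that $|\Tr(w^{k/r})|\leq d\rho^{k-2r}\|w\|^2$. By the second, the contribution is $O(\rho^k)$. This proves (2).
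\end{proof}

\subsection{Proof of Proposition \ref{prop:sum}}

Let $Q$ be the projection on the vectors whose sum vanishes over each final class of size at least $\alpha_NN$. For $0<\eps<1$ we construct an exploration, independent of $(\alpha_N)$, such that
\begin{equation}\label{eq:goal}
\mathbb P\big(h\leq0\ \text{ and }\ \lmax(QHQ)>5\eps\big)\longrightarrow0.
\end{equation}
The proposition follows by applying this to $H-x$ for $x$ in a finite net of $[-L,L]$, after absorbing $x$ in $Y_1$ and rescaling.

Let $\delta>0$ be small. The constants in $O(\delta)$ depend only on $\eps,L,d$, and $\delta$ is chosen in terms of them. Put
\[
\mathcal R=\{\eps<\Re\lambda<b+1,\ |\Im\lambda|<1\}.
\]
By Montel's theorem there are $\lambda_1,\dots,\lambda_p\in[b-1,b]$ and $\gamma>0$ with the following property. If two analytic $\mathcal M_d$-valued functions on $\{\Re\lambda>\eps/2\}$ are bounded by $1+2/\eps$ and differ by at most $2\gamma$ at the $\lambda_q$, then they differ by at most $\delta$ on $\mathcal R$. We use the exploration with these parameters.

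Consider a regular sequence. We may assume that each outcome admits some $\sigma^*$ for which $h\leq0$. We may also assume that each class has size either always at least $\alpha_NN$ or always less. Choose one vertex in each class. Let $\theta_\ell(\lambda)$ be the diagonal matrix that equals, on the whole class, the block of $\Theta_\ell(\lambda)$ at this vertex, computed for $\sigma^*$. Define
\begin{gather*}
\omega_\ell=\lambda-\sum_{\ell'\neq\ell}\theta_{\ell'},\qquad G=\Big(\lambda-\sum_\ell\theta_\ell\Big)^{-1},\qquad G_\ell=(\omega_\ell-Y_\ell)^{-1},\\
T_\ell=G^{-1}(QG_\ell^\circ Q)^\circ,\qquad\tilde G_\ell=G(1+T_\ell),\qquad\Gamma_\ell=(1-Q)G+QG_\ell Q.
\end{gather*}
Read on ports, these matrices do not depend on the admissible $\sigma$. The matrices $\omega_\ell$ and $G$ are constant on classes, so they commute with $Q$. Moreover
\begin{equation}\label{eq:bethe}
\sum_\ell\omega_\ell-(L-1)G^{-1}=\lambda.
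\end{equation}

By \eqref{eq:accuracy} and Lemma \ref{lem:subord}, on $\mathcal R$ the matrices $G_\ell^{-1}$ and $G^{-1}$ are bounded and have real part at least $\eps/2$, and $\Delta G_\ell=G+O(\delta)$. For every matrix $X$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:diagQ}
\|\Delta(QXQ)-\Delta X\|\leq3\|X\|(\alpha_NN)^{-1/2}.
\end{equation}
Hence, for $N$ large and uniformly on $\mathcal R$,
\begin{equation}\label{eq:approx}
T_\ell=G^{-1}QG_\ell^\circ Q+o(1),\qquad\tilde G_\ell^{-1}=\Gamma_\ell^{-1}+O(\delta).
\end{equation}
For $\Re\lambda\geq b-1$, the matrices $G^{-1}$, $G_\ell^{-1}$ and $\Gamma_\ell^{-1}$ differ from $\lambda$ by a bound that depends only on $L$. Since $b$ is large, $\|TJ_{\sigma,I}\|\leq\frac12$ there.

We work in the rectangle $\mathcal R'=\{2\eps<\Re\lambda<b,\ |\Im\lambda|<\eta_0\}$, with $\eta_0$ small, and study
\[
\chi(\lambda)=\det(1-T(\lambda)J).
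\]

\paragraph{Step 1: a bound off the real axis.}
Let $\lambda\in\mathcal R'$ with $\eta=\Im\lambda>0$. The case $\eta<0$ is symmetric. For $x$ in the range of $Q$, the vector $x'=G_\ell(QG_\ell Q)^{-1}x$ satisfies $Qx'=x$ and $\la x,\Gamma_\ell^{-1}x\ra=\la x',G_\ell^{-1}x'\ra$. Since also $\Im G^{-1}\geq\Im\omega_\ell\geq\eta$, we get $\Im\Gamma_\ell^{-1}\geq\Im\omega_\ell$. The function $\tilde G_\ell^{-1}-\Gamma_\ell^{-1}$ is analytic and $O(\delta)$ on $\mathcal R$, and self-adjoint on the real axis. Cauchy's estimate therefore gives
\[
\Im\tilde G_\ell^{-1}\geq\Im\omega_\ell-O(\delta)\eta.
\]

Suppose that $(1-TJ_{\sigma,I})y=y_0$. Let $\tilde G=\bigoplus_\ell\tilde G_\ell$, and let $G$ act on the ports of every color. The vector $v=G(1+J_{\sigma,I})y$ satisfies
\[
v=\tilde GJ_{\sigma,I}y+Gy_0.
\]
It takes a single value $v_i$ on the ports of a vertex $i\in I$, and the sum of $J_{\sigma,I}y$ over these ports is $(L-1)G^{-1}v_i$. Therefore
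\[
\la v,\tilde G^{-1}v\ra-(L-1)\sum_{i\in I}\la v_i,G^{-1}v_i\ra=\la v,\tilde G^{-1}Gy_0\ra.
\]
By \eqref{eq:bethe}, the imaginary part of the left side is at least $(1/L-O(\delta))\eta\|v\|^2$. So $\|v\|=O(\|y_0\|/\eta)$. As $y=G^{-1}v-\tilde G^{-1}(v-Gy_0)$, we obtain $\|(1-TJ_{\sigma,I})^{-1}\|=O(1/\eta)$.

Thus the zeros of $\chi$ in $\mathcal R'$ are real, and Lemma \ref{lem:logdet} gives constants $c,c_0$ such that
\begin{equation}\label{eq:growth}
\big|\esp\log|\chi(\lambda)|\big|\leq\exp(c|\Im\lambda|^{-c_0}).
\end{equation}
For $\Re\lambda\geq b-1$, the same lemma gives a bound that is independent of $\Im\lambda$.

\paragraph{Step 2: traces.}
Let $\lambda\in\mathcal R'$ be real, and let primes denote derivatives in $\lambda$. We have
\[
\theta_\ell'\leq0,\qquad-G_\ell'=G_\ell\omega_\ell'G_\ell,\qquad-G'=G(\omega_\ell'-\theta_\ell')G.
\]
By Cauchy's estimate, $\Delta G_\ell'=G'+O(\delta)$. It follows that
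\[
\Delta(G_\ell^\circ\omega_\ell'G_\ell^\circ)=-\Delta G_\ell'-(\Delta G_\ell)\omega_\ell'(\Delta G_\ell)=-G\theta_\ell'G+O(\delta).
\]
Using \eqref{eq:diagQ}, \eqref{eq:approx} and $Q\omega_\ell'Q\leq\omega_\ell'$, we get
\[
\Delta(T_\ell\omega_\ell'T_\ell^*)\leq-\theta_\ell'+O(\delta).
\]
Put $\Lambda_\ell=1/L-\theta_\ell'$. Then $\sum_{\ell'\neq\ell}\Lambda_{\ell'}\leq\omega_\ell'$, so \eqref{eq:lyap} holds for some $\rho<1$. Since $T'$ is bounded, for $\eta_0$ small it holds on all of $\mathcal R'$, with $\Lambda_\ell$ evaluated at $\Re\lambda$ and a slightly larger $\rho<1$.

Next, $\Tr(ETEJ)^k$ is a sum of boundedly many cyclic products of components of $\la\xi_C,T_\ell\xi_{C'}\ra$, where $C,C'$ are parts. By \eqref{eq:approx}, such a factor tends to zero if $C$ or $C'$ has size at least $\alpha_NN$. Otherwise it equals $\la\xi_C,(G^{-1}G_\ell)^\circ\xi_{C'}\ra+o(1)$, and $G^{-1}G_\ell\in\mathfrak A_\ell$. By Lemma \ref{lem:acyclic}, $\Tr(ETEJ)^k\to0$. Lemma \ref{lem:traces} now gives
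\[
\limsup_N|\esp\Tr(TJ)^k|\leq ck\rho^k\quad\text{on }\mathcal R'.
\]

For fixed $k$, the functions $\esp\Tr(TJ)^k$ are analytic on $\mathcal R'$. They are uniformly bounded, by the estimates in the proof of Lemma \ref{lem:traces}. Along a subsequence they converge for every $k$, and the series
\[
\varphi=-\sum_{k\geq1}\frac1k\lim_N\esp\Tr(TJ)^k
\]
defines an analytic function on the whole of $\mathcal R'$.

For $\Re\lambda>b-1$, apply Lemma \ref{lem:logdet} to $zT$ with $|z|\leq\frac32$. The analytic function $z\mapsto\esp\log\det(1-zTJ)$ has uniformly bounded real part. So its $k$-th Taylor coefficient is $O((2/3)^k)$, uniformly in $N$. We may thus exchange the limit and the sum, and $\esp\log\chi\to\varphi$ in this region.

\paragraph{Step 3: there are no zeros.}
Let $\psi_N=\esp[\chi'/\chi]$. The function $\esp\log|\chi|$ is harmonic off the real axis and for $\Re\lambda>b-1$. By \eqref{eq:growth} and the gradient estimate, $\psi_N$ is locally bounded on that set, uniformly in $N$. By Vitali's theorem, $\psi_N\to\varphi'$ on it.

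To cross the real axis we use a weight, as in Levinson's log-log theorem. Fix an integer $\nu>c_0$ and set $\varpi(\lambda)=\exp(-(\lambda-3\eps)^{-\nu})$. Let $\mathcal C$ be the boundary of the set
\[
\{|\arg(\lambda-3\eps)|\leq\pi/(4\nu),\ |\Im\lambda|\leq\eta_0/2,\ \Re\lambda\leq b-\tfrac12\}.
\]
On this set, $|\varpi(\lambda)|\leq\exp(-|\lambda-3\eps|^{-\nu}/\sqrt2)$. On $\mathcal C$ near $3\eps$, the gradient estimate gives $|\psi_N(\lambda)|\leq\exp(c'|\lambda-3\eps|^{-c_0})$. Hence $\varpi\psi_N$ is bounded on $\mathcal C$, uniformly in $N$. The residue theorem and dominated convergence give
\[
\esp\sum_{\substack{x\in(3\eps,b]\\ \chi(x)=0}}\varpi(x)=\frac1{2\pi i}\oint_{\mathcal C}\varpi\psi_N\longrightarrow\frac1{2\pi i}\oint_{\mathcal C}\varpi\varphi'=0.
\]
The weight is positive on $(3\eps,b]$. So with probability tending to one, $\chi$ has no zero in $[4\eps,b]$.

\paragraph{Step 4: back to $H$.}
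For real $\lambda$, consider the self-adjoint matrix on vertices
\begin{equation}\label{eq:M}
M(\lambda)=\sum_\ell\tilde G_\ell^{-1}-(L-1)G^{-1}.
\end{equation}
Suppose that $M(\lambda)v=0$ with $v\neq0$, and put $y_\ell=(G^{-1}-\tilde G_\ell^{-1})v$. Then $\sum_\ell y_\ell=G^{-1}v\neq0$ and $(Jy)_\ell=\tilde G_\ell^{-1}v$. Hence $TJy=y$ and $\chi(\lambda)=0$.

Since $b$ is large, $M(b)>0$. By Step 3 and continuity, $M(4\eps)>0$ with probability tending to one. As $G_\ell>0$, we have $Q\Gamma_\ell^{-1}Q\leq QG_\ell^{-1}Q$. By \eqref{eq:approx} and \eqref{eq:bethe}, at $\lambda=4\eps$,
\[
0\leq QMQ\leq Q\big(4\eps-H+O(\delta)\big)Q.
\]
For $\delta$ small this proves \eqref{eq:goal}.\qed

\subsection{Proof of Theorem \ref{th:main}}\label{sec:proofmain}

We first assume that all the matrices of $\bA_N$ are unitary.

\paragraph{Degree one.}
After rescaling, $P(\bA_N)=H$ and $P(\ba_N)=h$, where $Y_\ell$ is a polynomial in the $\ell$-th family. The sets in Proposition \ref{prop:sum} are classes of one of finitely many explorations, which do not depend on $(\alpha_N)$. Since this sequence is arbitrary, for $N$ large the conclusion holds with probability at least $1-\eps/2$ when $\alpha_N$ is replaced by a small constant $\alpha$. The Cauchy--Schwarz inequality then gives
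\begin{equation}\label{eq:classes}
H\leq\lmax(h)+2\eps+\frac c{\alpha N}\sum_CI_d\otimes\one_C\one_C^*,
\end{equation}
where $c$ depends on $\eps$ and $L$, and the sum is over the final classes of these explorations.

Call a uniformly bounded random matrix $X$ \emph{approximable} if for every $\tau>0$ there is $k$, independent of $N$ and of the families, with the following property. Some combination $Z$ of the $g(\bA_N)$, $g\in\mathcal F_k$, with possibly random coefficients bounded by $k$, satisfies $\esp\|X-Z\|_2^2\leq\tau N$.

Approximable matrices form a $*$-algebra that is stable under $\Delta$ and under limits in this mean square sense. It is therefore stable under continuous functional calculus, and the maps $\Phi_\ell$ preserve approximability of components. So does rounding. Indeed, for $x$ independent of $\zeta_t$, the number $x/\gamma'+\zeta_t$ is within $\tau$ of an integer with probability at most $2\tau$. The floor can thus be replaced by a continuous function, with a small error in mean square.

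By induction on the steps, the messages are approximable. They take finitely many values, so the projections on the classes are approximable too. If $Z$ approximates the projection on $C$ within $\|\cdot\|_2^2\leq\tau N$, then $\|\one_C-(\Delta Z)\one\|^2\leq\tau N$. By Markov's inequality, for every $\tau>0$ there is $k$ such that, with probability at least $1-\eps/2$,
\[
N^{-1}I_d\otimes\one_C\one_C^*\leq\tau+k\Pi_k\quad\text{for all classes }C.
\]
Inserting this in \eqref{eq:classes} proves the theorem in degree one.

\paragraph{Higher degree.}
We use the linearization for unitaries that goes back to Pisier \cite{Pis} and Lehner \cite{Leh}. If $P$ is self-adjoint of degree at most $2r$, write
\[
P=\sum_j\big(a_j\otimes w_j^*w_j'+a_j^*\otimes w_j'^*w_j\big),
\]
with monomials $w_j,w_j'$ of degree at most $r$. Let $R$ be the column whose entries are the $I_d\otimes w_j+a_j\otimes w_j'$ and the constant $(c-\sum_j(1+a_j^*a_j))^{1/2}$, with $c$ large. For unitary arguments, $R^*R=c+P$. The polynomial $P^\flat=\left(\begin{smallmatrix}0&R\\R^*&0\end{smallmatrix}\right)$ has degree at most $r$, and
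\begin{equation}\label{eq:lin}
\lmax(P^\flat)^2=c+\lmax(P)
\end{equation}
both at $\bA_N$ and at $\ba_N$.

Suppose that $P^\flat(\bA_N)\leq t+k\Pi_k$ with $t=\lmax(P^\flat(\ba_N))+\eps$. Test this inequality on $(Rv/t,v)$. Multiplying an element of $\mathcal F_k$ by a monomial of degree at most $r$ gives an element of $\mathcal F_{k+r}$. Hence, for some $k'$,
\[
\|Rv\|^2\leq t^2\|v\|^2+k'\la v,\Pi_{k'}v\ra.
\]
By \eqref{eq:lin}, this is \eqref{eq:main} for $P$ with an error $O(\eps)$. We conclude by induction on the degree.

\paragraph{General matrices.}
The real and imaginary parts $B$ of a contraction can be written as $V+V^*$, where $V=B/2+i(1-B^2/4)^{1/2}$ is unitary. These unitaries form families satisfying (H), and their free copies are the same functions of $\ba_N$. So \eqref{eq:main} holds with $\Pi_k$ built from the $V$. Each $V$ is a uniform limit of polynomials in $B$, and $\Delta$ is contractive. Hence this matrix $k\Pi_k$ is at most $\eps+k'\Pi_{k'}$, where $\Pi_{k'}$ is built from $\bA_N$.\qed

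\subsection{Proof of Theorem \ref{th:outliers}}

Let $c$ bound the norms of $P(\bA_N)$ and $P(\ba_N)$. There is a finite set of real polynomials $f$ with the following property. For every nonempty compact set $K\subset[-c,c]$, one of them satisfies $|f|\leq\eps/2$ on $K$, and $f\geq1$ at the points of $[-c,c]$ at distance more than $\eps$ from $K$. This follows from the Weierstrass theorem and compactness for the Hausdorff distance.

Apply Theorem \ref{th:main} to all the polynomials $f(P)^2$. For some $k$, with probability at least $1-\eps$, the polynomial $f$ associated with $K=\Sp P(\ba_N)$ satisfies
\[
f(P(\bA_N))^2\leq\eps^2+k\Pi_k.
\]
A unit vector $v\in\mathcal O$ can be written as $f(P(\bA_N))v'$ with $\|v'\|\leq1$. For every unit vector $w\perp\mathcal V_k$,
\[
|\la w,v\ra|\leq\|f(P(\bA_N))w\|\leq\eps.
\]
So $v$ is within $\eps$ of $\mathcal V_k$. As $\eps<1$, the projection on $\mathcal V_k$ is injective on $\mathcal O$, which bounds the dimension.\qed

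\subsection{Proof of Theorem \ref{th:signed}}

It suffices to show that $\lmax(P(\bA_N))-\lmax(P(\ba_N))\to0$ in probability for every self-adjoint $P$. Indeed, applied to $-(P-x)^2$ for $x$ in a finite net, this compares the distances from $x$ to the two spectra. After conjugation by a common uniform signed permutation, all the families are invariant under signed permutations.

\paragraph{Upper bound.}
Let $v$ be a top unit eigenvector of $P(\bA_N)$, and let $D$ be an independent diagonal matrix of uniform signs. The families $D\bA_ND$ have the same law as $\bA_N$, their free copies are $D\ba_ND$, and $g(D\bA_ND)=Dg(\bA_N)D$ for $g\in\mathcal F_k$. Test \eqref{eq:main} for these families on $Dv$. With probability at least $1-\eps$,
\[
\lmax(P(\bA_N))\leq\lmax(P(\ba_N))+\eps+\frac kN\sum_{g\in\mathcal F_k}\big\|\big(I_d\otimes\one^*Dg(\bA_N)^*\big)v\big\|^2.
\]
The last term has expectation $O(1/N)$, which proves the upper bound.

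\medskip
For the lower bound, we need to know that the top of the spectrum of $h$ can be seen from a single cell.

\begin{Lem}\label{lem:mass}
For every $\eps>0$ there is $c_1>0$, independent of $N$ and of the $Y_\ell$, with the following property. For some $\ell$, the compression to a cell of color $\ell$ of the spectral projection of $h$ on $[\lmax(h)-\eps,\infty)$ has norm at least $c_1$.
\end{Lem}

\begin{proof}
Otherwise there is a sequence of examples along which all these compressions tend to zero and $\lmax(h)$ tends to some $x_1$. Put $x_0=x_1-\eps/2$. Let $K_\ell(\lambda)$ be the compression of $(\lambda-h)^{-1}1_{(-\infty,x_0]}(h)$ to a cell of color $\ell$, and let $K=\Delta K_\ell$, which does not depend on $\ell$.

On $\{\Re\lambda>x_0\}$, these functions are analytic. They are locally uniformly bounded, and so are their inverses, because their real parts are locally uniformly positive. By Lemma \ref{lem:subord}, the functions
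\[
(K_\ell^{-1}+Y_\ell)^\circ\qquad\text{and}\qquad\sum_\ell(K_\ell^{-1}+Y_\ell)-(L-1)K^{-1}-\lambda
\]
tend to zero for $\Re\lambda>L+1$. By Vitali's theorem, applied to their coefficients along arbitrary unit vectors, they also tend to zero at $\lambda=x_1-\eps/4$. At this point we therefore have
\begin{equation}\label{eq:cells}
\lambda-h=\sum_\ell\hat K_\ell^{-1}-(L-1)K^{-1}+o(1),
\end{equation}
where $\hat K_\ell$ acts as $K_\ell$ on every cell of color $\ell$.

Since $K_\ell>0$, we have $\la v,K_\ell^{-1}v\ra\geq\la v_i,K(i,i)^{-1}v_i\ra$ for every $v$ and $i$. Root each tree of the forest at a point, and use this inequality in each cell at the point closest to the root. Every point is used by at least $L-1$ cells. So the right side of \eqref{eq:cells} is at least $-o(1)$, which contradicts $\lmax(h)\to x_1$.
\end{proof}

\paragraph{Lower bound.}
By the reductions of Section \ref{sec:proofmain} and by \eqref{eq:lin}, it suffices to treat $H$ and $h$. Now $A_\ell$ is replaced by $D_\ell A_\ell D_\ell$, where the $D_\ell$ are independent diagonal matrices of uniform signs on ports. The signs do not affect the maps $\Phi_\ell$, hence the exploration. They do not affect the spectrum of $h$ either, since $u_{\ell,i}\mapsto\pm u_{\ell,i}$ is implemented by a unitary of $\ell^2(\mathbb F)$.

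Fix $x_0\in[-L,L]$ and $\eps>0$. We must show that the event
\[
\mathcal E=\{\lmax(H)\leq x_0,\ \lmax(h)\geq x_0+2\eps\}
\]
has probability tending to zero. The functions $x\mapsto(\lambda-x)^{-1}$, $\lambda\in[b-1,b]$, span a dense subspace of $C([-L,L])$. So there is a real function $f(x)=\sum_{q\leq p}\beta_q(\lambda_q-x)^{-1}$ such that
\[
f\geq0\text{ on }[-L,L],\qquad f\leq1\text{ on }[-L,x_0],\qquad f\geq5/c_1\text{ on }[x_0+\eps,L].
\]
We explore with these points $\lambda_q$ and a small accuracy $\gamma$. Consider a regular sequence. We may assume that each outcome admits some $\sigma^*$ with $\lmax(h)\geq x_0+2\eps$.

For $\lambda=\lambda_q$, let $\theta_\ell$ be the final messages. Define $\omega_\ell$, $G$ and $G_\ell$ from them as before, without the signs, and now put $T_\ell=G^{-1}G_\ell^\circ$. By \eqref{eq:accuracy}, the matrix $W=\sum_q\beta_qG_\ell(\lambda_q)$ is within $O(\gamma)$ of the compression of $f(h)$, for $\sigma^*$, to a cell of color $\ell$. By Lemma \ref{lem:mass}, for some $\ell$, which we may take fixed along the sequence, $W$ has an eigenvalue at least $4$.

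Let $\phi\geq0$ be continuous, equal to $0$ on $(-\infty,3]$ and to $1$ on $[4,\infty)$. Then $B=\phi(W)/\Tr\phi(W)$ is a density matrix in $\mathfrak A_\ell$, and $\Tr(BW)\geq3$. We claim that for each $\lambda=\lambda_q$,
\begin{equation}\label{eq:claim}
\Tr\big(D_\ell BD_\ell(\lambda-H)^{-1}\big)=\Tr(BG_\ell)+O(\gamma)+o(1)
\end{equation}
in probability. For $\gamma$ small, this gives $\Tr(D_\ell BD_\ell f(H))\geq2$ with probability tending to one. On $\mathcal E$ we have $f(H)\leq1$, so the claim finishes the proof.

To prove \eqref{eq:claim}, conjugate each matrix of color $\ell'$ by $D_{\ell'}$, and keep the same notation. With $\tilde G_{\ell'}=G(1+T_{\ell'})=G_{\ell'}+O(\gamma)$, the matrix \eqref{eq:M} is
\[
M=\Big(1-\sum_{\ell'}T_{\ell'}(1+T_{\ell'})^{-1}\Big)G^{-1}=\lambda-H+O(\gamma).
\]
Since $b$ is large, $G^{-1}M^{-1}$ is the geometrically convergent sum of all alternating products of the $T_{\ell'}$, including the empty one. Hence
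\[
(\lambda-H)^{-1}=G_\ell+G_\ell\Big(\sum T_{\ell_1}\cdots T_{\ell_k}\Big)G^{-1}G_\ell+O(\gamma),
\]
where the sum is over $k\geq1$ and $\ell\neq\ell_1\neq\dots\neq\ell_k\neq\ell$. The matrix $B'=G^{-1}G_\ell BG_\ell$ has bounded trace norm and, before conjugation by the signs, belongs to $\mathfrak A_\ell$. It remains to show that each term $\Tr(B'T_{\ell_1}\cdots T_{\ell_k})$ tends to zero in probability.

By Lemma \ref{lem:traces}(1), applied conditionally on the signs to a singular value decomposition of $B'$, we may insert $E$ between all the factors. As $\Delta T_{\ell'}=0$, averaging over the signs gives
\[
\esp\|\la\xi_C,T_{\ell'}\xi_{C'}\ra\|^2=O\big(1/\max(|C|,|C'|)\big).
\]
So only singletons contribute. We are left with boundedly many products of scalar components of
\[
B'(i_k,i_0),\quad T_{\ell_1}(i_0,i_1),\quad\dots,\quad T_{\ell_k}(i_{k-1},i_k),
\]
where the $\{i_j\}$ are parts. The signs do not change their absolute values. If $i_0\neq i_k$, such a product tends to zero by Lemma \ref{lem:acyclic}.

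If $i_0=i_k$, we show by induction on $k$ that the product of the $T$ factors alone tends to zero. It vanishes for $k=1$, and Lemma \ref{lem:acyclic} applies if $\ell_1\neq\ell_k$. Let $\ell_1=\ell_k$, so that $k\geq3$. If $i_1=i_{k-1}$, we drop the first and last factors and use the induction hypothesis. If $i_1\neq i_{k-1}$, these two factors either vanish or form the off-diagonal entry $(i_{k-1},i_1)$ of an element of $\mathfrak A_{\ell_1}$, obtained by inserting the projection on the port of $i_0$. Then Lemma \ref{lem:acyclic} applies again. This proves \eqref{eq:claim}.\qed

\end{document}
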